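\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[First order mean field games]
{Lipschitz estimates for first order mean field games on Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that first order mean field games with increasing local coupling and positive initial density have a Lipschitz value function and a bounded density, in every dimension and on every closed manifold. Both the problem with a prescribed terminal cost and the planning problem are treated. The system reduces to an elliptic equation which degenerates where the density vanishes, and earlier gradient bounds restricted the coupling or the dependence of the Hamiltonian on the space variable. We allow this dependence to have the same order as the Hamiltonian itself, and we need no growth or nondegeneracy condition on the coupling near zero density. When the coupling tends to $-\infty$ at zero density, the estimates yield smooth solutions.
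\end{abstract}

\maketitle

\section{Introduction}

In a mean field game without diffusion, the regularity of equilibria depends on two {\em a priori} bounds, one for the density of the players and one for the gradient of their value function. In this paper we derive both for the system
\begin{equation}\label{mfg}
\left\{
\begin{aligned}
&-u_t+H(x,\nabla u)=f(m),\\
&\ m_t-\dv\big(mH_p(x,\nabla u)\big)=0
\end{aligned}\right.
\qquad\text{in } Q=(0,T)\times M,
\end{equation}
where $(M^n,g)$ is a closed connected Riemannian manifold. The boundary condition is either
\begin{equation}\label{bcT}
m(0,\cdot)=m_0,\qquad u(T,\cdot)=u_T,
\end{equation}
or that of the planning problem,
\begin{equation}\label{bcP}
m(0,\cdot)=m_0,\qquad m(T,\cdot)=m_1 .
\end{equation}
Such systems were introduced by Lasry and Lions \cite{LL}; see also Huang, Malham\'e and Caines \cite{HMC}.

We assume that $H\in C^1(T^*M)$ is strictly convex in $p$, and that there are $q>1$, $R\ge1$ and $c_0,C_0>0$ such that $H$ is $C^3$ for $|p|\ge R$ and satisfies there
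\begin{equation}\label{H1}
H_{p_ip_j}\xi_i\xi_j\ge c_0|p|^{q-2}|\xi|^2,
\end{equation}
\begin{equation}\label{H2}
|\partial_x^\alpha\partial_p^\beta H|\le C_0|p|^{q-|\beta|},\qquad |\alpha|+|\beta|\le3,
\end{equation}
in the charts of a finite atlas. Up to the values of the constants these conditions do not depend on the atlas. They hold for $H=|p|^q/q-V(x)$ with $V\in C^3(M)$, and also when $|p|$ is replaced by the dual of a smooth strongly convex Finsler norm.

The coupling $f\in C^\infty(0,\infty)$ is assumed to satisfy
\begin{equation}\label{F1}
f'>0,\qquad \lim_{m\to\infty}f(m)=\infty,
\end{equation}
and, for some $\gamma\in(0,2/q)$ and all large $m$,
\begin{equation}\label{F2}
m^2f''\le C_0f^{\gamma}\,(f+mf').
\end{equation}
We write $f(0)\in[-\infty,\infty)$ for the limit of $f$ at $0$. Condition \eqref{F2} holds for $m^r$ with $r>0$, for $\log m$, for $e^m$, and whenever $mf''\le Cf'$.

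We call $(u,m)\in W^{1,\infty}(Q)\times L^\infty(Q)$ a {\em Lipschitz solution} if $m\ge0$, the first equation in \eqref{mfg} holds almost everywhere in $Q$, and
\begin{equation}\label{weak}
\int_Q m\big(\varphi_t-H_p(x,\nabla u)\cdot\nabla\varphi\big)
=\int_M m_1\varphi(T,\cdot)-\int_M m_0\varphi(0,\cdot)
\end{equation}
for every Lipschitz function $\varphi$. In case \eqref{bcT} we require $u(T,\cdot)=u_T$, and use only those $\varphi$ which vanish at $t=T$.

Weak solutions of \eqref{mfg}--\eqref{bcT} on the torus were constructed by Cardaliaguet \cite{C} and Cardaliaguet and Graber \cite{CG}; for the planning problem see \cite{GMST}, \cite{OPS}. Under relations between the dimension and the growth of $H$ and $f$, the value function is H\"older continuous \cite{C} and has Sobolev regularity \cite{CPT}. Sobolev estimates for the density were derived in \cite{GM}. Bounds for the density were obtained by Lavenant and Santambrogio \cite{LS} for the quadratic Hamiltonian, and by Gomes and Seneci \cite{GS} for Hamiltonians independent of $x$.

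Gradient bounds go back to Lions \cite{Lions}, who observed that eliminating $m$ turns \eqref{mfg} into a quasilinear elliptic equation in $(t,x)$. Mu\~noz \cite{M1} developed this approach on the torus, for Hamiltonians of quadratic growth and terminal costs which are strictly increasing in $m$; see also \cite{M2}. He obtained classical solutions when $f(0)=-\infty$, under an assumption which makes the quadratic part of $H$ independent of $x$. For finite $f(0)$ he proved Lipschitz continuity when the data do not depend on $x$. Porretta \cite{Po} derived gradient bounds for the planning problem in convex domains, with a Hamiltonian $H(p)$, a potential, and an entropy term in the coupling. Bocchi and Porretta \cite{BP} treated closed manifolds for $H=|p|^2/2$ and logarithmic coupling. Much more is known for $n=1$; see \cite{MM}, \cite{CMP}. As far as we know, for $n\ge2$ the Lipschitz continuity of the value function in \eqref{mfg}--\eqref{bcT} has remained open, even for $H=|p|^2/2-V(x)$ and $f(m)=m$ on the torus with smooth positive $m_0$.

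\begin{theorem}\label{th1}
Assume \eqref{H1}--\eqref{F2}, and let $m_0$ be positive and Lipschitz. In case \eqref{bcT} assume that $u_T\in C^{1,1}(M)$ and $H\in C^{1,1}_{\rm loc}(T^*M)$. In case \eqref{bcP} assume that $m_1$ is positive and Lipschitz, with $\int_M m_1=\int_M m_0$. Then there is a Lipschitz solution $(u,m)$, and
\begin{equation}\label{main}
\|u\|_{W^{1,\infty}(Q)}+\|m\|_{L^\infty(Q)}+\|f(m)\|_{L^\infty(Q)}\le C .
\end{equation}
Moreover, $u\ge v$ for every Lipschitz function $v$ with
\begin{equation}\label{sub}
-v_t+H(x,\nabla v)\le f(m)\ \text{ a.e. in } Q,\qquad v(T,\cdot)\le u(T,\cdot).
\end{equation}
Any two Lipschitz solutions have the same density $m$, and their gradients $\nabla u$ agree almost everywhere on $\{m>0\}$.
\end{theorem}

The constant in \eqref{main} depends only on $(M,g)$, $T$, $f$, the constants in \eqref{H1}--\eqref{F2}, the $C^1$ norm of $H$ on $\{|p|\le R\}$, and the Lipschitz norms of $\log m_0$ and $\log m_1$. In case \eqref{bcT} it depends, in place of $m_1$, on the $C^{1,1}$ norms of $u_T$ and of $H$ on $\{|p|\le R\}$. We call such constants {\em uniform}.

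The theorem allows the density to vanish at later times. The maximality in \eqref{sub} then identifies $u$ as the value function also in the region which the players have left. When the hypotheses of \cite{CG} hold as well, the uniqueness theorem there shows that every weak solution has the bounded density $m$ and agrees with $u$ almost everywhere on $\{m>0\}$.

\begin{theorem}\label{th2}
Suppose in addition that $f(0)=-\infty$, that $H$ is smooth with $H_{pp}>0$ everywhere, and that the boundary data are smooth. Then $u,m\in C^\infty(\ol Q)$ and $m>0$ on $\ol Q$. The solution is unique, up to adding a constant to $u$ in case \eqref{bcP}.
\end{theorem}

\begin{remark}
Both theorems apply to couplings $f(m/\rho(x))+V(x)$ with $\rho>0$ and $V$ smooth. One absorbs $V$ into $H$ and uses the density $m/\rho$ with respect to the metric $\rho^{2/n}g$. We do not treat manifolds with boundary or initial densities which vanish somewhere.
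\end{remark}

The bound for $u$ itself comes from comparing $(m,mH_p)$ with a fixed flow of strictly positive density. It rests on the following inequality, where $f_\ep(m)=f(m)+\ep\log m$.

\begin{theorem}\label{th3}
Assume \eqref{H1}--\eqref{F1} and let $0<\lambda<1$. There are $\theta,C>0$ such that
\begin{equation}\label{key}
(\bar m-m)\,\tau+\big(mH_p(x,p)-\bar m\bar b\big)\cdot p\ \ge\ \theta\,(|\tau|+|p|)-C
\end{equation}
whenever $0\le\ep\le1$, $m>0$, $\tau=H(x,p)-f_\ep(m)$, $\lambda\le\bar m\le\lambda^{-1}$ and $|\bar b|\le\lambda^{-1}$.
\end{theorem}

The main new step is a maximum principle for the density (Proposition~\ref{density}), which needs no information on the gradient of $u$. When the leading part of $H$ depends on $x$, Bernstein's method produces an error term proportional to $mf'(m)$, and the density bound controls it. For the gradient we then use an auxiliary function of the type found in \cite{Lions}, \cite{M1}, \cite{Po}. We also use an idea of Mu\~noz \cite{M1}: the maximum principle for $u_t$ bounds $m$ from below at points where $H(x,\nabla u)$ is nearly maximal. Thus the gradient estimate involves $f$ only on a compact subinterval of $(0,\infty)$.

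Section~\ref{S2} collects the basic identities. In Section~\ref{S3} we prove Theorem~\ref{th3} and bound $u$. Section~\ref{S4} contains the boundary estimates. The density is estimated in Section~\ref{S5} and the gradient in Section~\ref{S6}. Theorems~\ref{th1} and \ref{th2} are proved in Section~\ref{S7}.

\section{Preliminaries}\label{S2}

We take $\ep=0$ if $f(0)=-\infty$, and $0<\ep\le1$ otherwise. Then $f_\ep$ is a diffeomorphism of $(0,\infty)$ onto $\R$. Until the end of Section~\ref{S6}, except in the proof of Theorem~\ref{th3}, we assume that $H$ is smooth with $H_{pp}>0$ and that the boundary data are smooth. We let $(u,m)\in C^\infty(\ol Q)$, $m>0$, solve \eqref{mfg} with $f_\ep$ in place of $f$, together with \eqref{bcT} or \eqref{bcP}. The letters $c$ and $C$ denote positive uniform constants. They never depend on $\ep$.

Let $L(x,p)=p\cdot H_p-H$. Integrating \eqref{H1} along rays and using \eqref{H2}, we find
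\begin{equation}\label{growth}
c|p|^q-C\le H,\,L\le C(1+|p|^q).
\end{equation}

For $\varphi\in C^2(\ol Q)$ put
\[
m[\varphi]=f_\ep^{-1}\big(-\varphi_t+H(x,\nabla\varphi)\big),\qquad
\cQ[\varphi]=\dv\big(m[\varphi]H_p(x,\nabla\varphi)\big)-\partial_t m[\varphi].
\]
Then \eqref{mfg} reads $m=m[u]$, $\cQ[u]=0$. The expression $\cQ[\varphi]$ is the space-time divergence of the field $\cA=(-m[\varphi],m[\varphi]H_p)$, which depends only on $(x,\varphi_t,\nabla\varphi)$. The Jacobian of $\cA$ with respect to $(\varphi_t,\nabla\varphi)$ is symmetric, with quadratic form
\begin{equation}\label{elliptic}
(\tau,\xi)\mapsto \frac{(\tau-H_p\cdot\xi)^2}{f_\ep'(m)}+mH_{pp}(\xi,\xi).
\end{equation}
So $\cQ$ is elliptic.

Along the solution we write
\[
\ell=\log m,\quad w=f_\ep(m),\quad \chi=mf_\ep'(m),\quad \chi_\ell=mf'(m)+m^2f''(m).
\]
Thus $dw=\chi\,d\ell$ and $d\chi=\chi_\ell\,d\ell$. We also write
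\[
E=H(x,\nabla u),\quad b=H_p(x,\nabla u),\quad a=H_{pp}(x,\nabla u),\quad L=L(x,\nabla u),
\]
and $|\xi|_a^2=a(\xi,\xi)$. Let $X=\partial_t-b\cdot\nabla$, and define
\begin{align*}
\cM\psi&=X(X\psi)+\chi\dv(a\nabla\psi),\\
\cL\psi&=\chi X(\chi^{-1}X\psi)+\chi\dv(a\nabla\psi)+a(\nabla w,\nabla\psi),\\
\cB&=X(\dv b)+\dv(a\nabla w).
\end{align*}
Both $\cM$ and $\cL$ are elliptic in $\ol Q$ and have no zeroth order term. For either of them and any smooth function $\Gamma$ of one variable,
\begin{equation}\label{chain}
\cM\,\Gamma(\psi)=\Gamma'\cM\psi+\Gamma''\big((X\psi)^2+\chi|\nabla\psi|_a^2\big),
\end{equation}
with $\cL$ in place of $\cM$ on both sides in the second case.

\begin{lemma}\label{ident}
We have
\begin{equation}\label{first}
Xu=-(L+w),\qquad X\ell=\dv b,\qquad XE=-b\cdot\nabla w,
\end{equation}
\begin{equation}\label{second}
\cM\ell=\cB-\chi_\ell|\nabla\ell|_a^2,\qquad \cL u_t=0,\qquad \cL E=\chi\cB+|\nabla w|_a^2,
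\end{equation}
and for every $\psi$,
\begin{equation}\label{LM}
\cL\psi=\cM\psi-\frac{\chi_\ell}{\chi}(\dv b)\,X\psi+a(\nabla w,\nabla\psi).
\end{equation}
\end{lemma}

\begin{proof}
The first two formulas in \eqref{first} restate \eqref{mfg}. Differentiating $u_t=E-w$ in local coordinates gives
\begin{equation}\label{Xp}
Xu_i=H_{x_i}-w_i .
\end{equation}
Since $Xx_i=-b^i$, the formula for $XE$ follows. Next, \eqref{LM} holds because $X\chi=\chi_\ell\dv b$. The formula for $\cM\ell$ follows from
\[
\dv(a\nabla w)=\chi\dv(a\nabla\ell)+\chi_\ell|\nabla\ell|_a^2 .
\]

Differentiating \eqref{mfg} in $t$ and using $b_t=a\nabla u_t$, we obtain
\[
Xu_t=-\chi\ell_t,\qquad X\ell_t=\dv(a\nabla u_t)+a(\nabla u_t,\nabla\ell).
\]
Hence $\cL u_t=0$. Finally, $E=u_t+w$ and $\chi^{-1}Xw=\dv b$, so $\cL E=\cL w=\chi\cB+|\nabla w|_a^2$.
\end{proof}

Let
\[
P=|\nabla u|,\qquad N=P^{q-2}|\nabla^2u|+P^{q-1}.
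\]
The first inequality below is a form of Bochner's formula for Hamiltonians; compare \cite{Oh}.

\begin{lemma}\label{bochner}
At points where $P\ge R$,
\begin{equation}\label{B}
\cB\ge cN^2-CP^{2q-2},\qquad |\dv b|\le CN,
\end{equation}
\begin{equation}\label{Mu}
|\cM u-a(\nabla u,\nabla w)|\le C\big(\chi N+P^{2q-1}\big).
\end{equation}
\end{lemma}

\begin{proof}
Cover $M$ by finitely many charts in which $\det g=1$, so that $\dv Y=\partial_iY^i$. Let $U=(u_{ij})$ be the coordinate Hessian. It differs from $\nabla^2u$ by $O(P)$. By \eqref{Xp},
\begin{equation}\label{Xb}
Xb^i=S^i-a^{ij}w_j,\qquad S^i=H_{p_ip_j}H_{x_j}-H_{p_ix_j}H_{p_j}.
\end{equation}
Since $X(\partial_ib^i)=\partial_i(Xb^i)+\partial_ib^j\,\partial_jb^i$, we get
\[
\cB=\partial_ib^j\,\partial_jb^i+\partial_i\big(S^i(x,\nabla u)\big).
\]
By \eqref{H2} we have $|S|+|S_x|\le CP^{2q-2}$ and $|S_p|\le CP^{2q-3}$, and
\[
\partial_jb^i=a^{ik}u_{kj}+O(P^{q-1}).
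\]
Therefore $|\dv b|\le CN$ and $\cB\ge\operatorname{tr}(aUaU)-CP^{q-1}N$. By \eqref{H1},
\[
\operatorname{tr}(aUaU)\ge cP^{2q-4}|U|^2\ge cN^2-CP^{2q-2},
\]
and \eqref{B} follows from Young's inequality.

From $L=u_ib^i-E$, \eqref{first}, \eqref{Xp} and \eqref{Xb} we obtain
\[
XL=H_{x_i}b^i+u_iS^i-a(\nabla u,\nabla w)=-a(\nabla u,\nabla w)+O(P^{2q-1}).
\]
By \eqref{first},
\[
\cM u=-XL-\chi\dv b+\chi\dv(a\nabla u).
\]
Since $|\dv(a\nabla u)|\le CN$ by \eqref{H2}, this gives \eqref{Mu}.
\end{proof}

Condition \eqref{F2} will be used only through the next lemma.

\begin{lemma}\label{chi}
There is a uniform $m^\sharp\ge1$ such that for $m\ge m^\sharp$,
\begin{equation}\label{chibounds}
w\ge2,\qquad \chi_\ell\le Cw^\gamma(w+\chi),\qquad \chi\le Cw^{1+\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
For $m\ge1$ we have $f\le w$ and $mf'\le\chi$. So the first two inequalities follow from \eqref{F1} and \eqref{F2}. Let $C_1$ be the constant in the second one. Choose $C_2>\max\{1,2C_1\}$ so that $r=\chi-C_2w^{1+\gamma}$ is negative at $m^\sharp$. At a zero of $r$ beyond $m^\sharp$ we would have $\chi\ge w$, and hence
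\[
\frac{dr}{d\ell}\le\big(2C_1-C_2(1+\gamma)\big)w^\gamma\chi<0 .
\]
This is impossible at a first zero, so $r$ stays negative.
\end{proof}

\section{Proof of Theorem~\ref{th3} and the $C^0$ estimate}\label{S3}

\begin{proof}[Proof of Theorem~\ref{th3}]
Write $w=f_\ep(m)$. The left side of \eqref{key} equals
\[
(m-\bar m)w+mL+\bar m\,(H-\bar b\cdot p).
\]
By \eqref{growth} the last term is at least $c(|H|+|p|)-C$, and $L\ge-A$ for some $A>0$. Since $|\tau|\le|H|+|w|$, it suffices to show that
\begin{equation}\label{scalar}
(m-\bar m)w-Am\ge c|w|-C.
\end{equation}
Choose $m^*\ge2/\lambda$ with $f(m^*)\ge4A$. If $m\ge m^*$, the left side of \eqref{scalar} is at least $mw/4\ge w/4$. If $m\le\lambda/2$ and $w\le0$, it is at least $\lambda|w|/2-A$. In the remaining cases $m$ and $|w|$ are bounded independently of $\ep$. This proves \eqref{scalar}.
\end{proof}

In case \eqref{bcP} we may add a constant to $u$. We normalize it so that the sets $\{u>0\}$ and $\{u<0\}$ both have measure at most $|Q|/2$.

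\begin{proposition}\label{C0}
We have $\max_{\ol Q}|u|\le C$.
\end{proposition}

\begin{proof}
We first choose a comparison flow. In case \eqref{bcT} let $\bar m=m_0$ and $\bar b=0$. In case \eqref{bcP} let
\[
\bar m=\Big(1-\frac tT\Big)m_0+\frac tT\,m_1,\qquad \bar m\bar b=\nabla h,\qquad \Delta h=\frac{m_1-m_0}{T}.
\]
In both cases $\bar m_t=\dv(\bar m\bar b)$, and $\bar m$, $1/\bar m$, $|\bar b|$ are uniformly bounded. Subtracting the two continuity equations gives
\begin{equation}\label{difference}
\int_Q(\bar m-m)\varphi_t+(mb-\bar m\bar b)\cdot\nabla\varphi=0
\end{equation}
for every Lipschitz $\varphi$, provided that $\varphi(T,\cdot)=0$ in case \eqref{bcT}.

We now use De Giorgi's truncation method. Let $k_0=\max|u_T|$ in case \eqref{bcT} and $k_0=0$ in case \eqref{bcP}. For $k\ge k_0$ take $\varphi=(u-k)^+$ in \eqref{difference}, and put $A_k=\{u>k\}$. By Theorem~\ref{th3},
\[
\int_Q|\varphi_t|+|\nabla\varphi|\le C|A_k|.
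\]
The function $\varphi$ vanishes on $\{t=T\}$ or on half of $Q$. The Sobolev--Poincar\'e inequality therefore gives $\|\varphi\|_{L^{(n+1)/n}(Q)}\le C|A_k|$. By H\"older's inequality,
\[
y(k):=\int_Q(u-k)^+\le C|A_k|^{\frac{n+2}{n+1}} .
\]
Since $y'(k)=-|A_k|$ for almost every $k$, we have $(y^{1/(n+2)})'\le-c$ as long as $y>0$. Also $y(k_0)\le C$. Thus $y(k_0+C)=0$, which bounds $u$ from above. The lower bound is obtained in the same way from $\varphi=\min\{u+k,0\}$.
\end{proof}

\section{Boundary estimates}\label{S4}

In case \eqref{bcT} the terminal density is not prescribed. We estimate it by barriers whose densities depend only on $t$.

\begin{lemma}\label{terminal}
In case \eqref{bcT} we have $m\le C$ and $w\ge-C$ on $\{t=T\}$.
\end{lemma}

\begin{proof}
By the method of characteristics there is a uniform $\delta\in(0,T)$ such that
\[
-v_t+H(x,\nabla v)=0,\qquad v(T,\cdot)=u_T
\]
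has a smooth solution on $[T-\delta,T]\times M$ with uniformly bounded $C^2$ norm. Using Proposition~\ref{C0}, choose uniform constants $\Lambda$ and $K$ with
\[
\Lambda>\max|\dv H_p(x,\nabla v)|,\qquad \delta K\ge\max|u-v|,\qquad K>|f(1)|.
\]
Let $m_*<1$ and $m^*>1$ be defined by $f_\ep(m_*)=-K$ and $f(m^*)=K$. Put
\[
\ul m(t)=m_*e^{-\Lambda(t-T+\delta)},\qquad \ol m(t)=m^*e^{\Lambda(t-T+\delta)},
\]
\[
\ul u=v+\int_t^Tf_\ep(\ul m(s))\,ds,\qquad \ol u=v+\int_t^Tf_\ep(\ol m(s))\,ds .
\]
Then $m[\ul u]=\ul m$ and $m[\ol u]=\ol m$. Consequently,
\[
\cQ[\ul u]=\ul m\big(\dv H_p(x,\nabla v)+\Lambda\big)>0,\qquad
\cQ[\ol u]=\ol m\big(\dv H_p(x,\nabla v)-\Lambda\big)<0 .
\]
The coefficients of the elliptic operator $\cQ$ depend only on $x$ and on first derivatives. Hence $u-\ul u$ has no interior minimum and $u-\ol u$ has no interior maximum. At $t=T-\delta$ we have
\[
\ul u\le v-\delta K\le u\le v+\delta K\le\ol u,
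\]
and at $t=T$ the three functions $\ul u$, $u$, $\ol u$ agree. So $\ul u\le u\le\ol u$ on $[T-\delta,T]\times M$, and $\ol u_t\le u_t\le\ul u_t$ at $t=T$. This means that
\[
m_*e^{-\Lambda\delta}\le m(T,\cdot)\le m^*e^{\Lambda\delta}.
\]
The upper bound is uniform. If $f(0)=-\infty$, then $\ep=0$ and $m_*$ is uniform too. If $f(0)$ is finite, then
\[
w(T,\cdot)\ge f_\ep(m_*e^{-\Lambda\delta})\ge-K-\big(f(1)-f(0)\big)-\Lambda\delta .
\]
This completes the proof.
\end{proof}

Let $m_-=\min m_0$ in case \eqref{bcT}, and $m_-=\min\{\min m_0,\min m_1\}$ in case \eqref{bcP}. Let $\bar E=\max_{\ol Q}E$.

\begin{proposition}\label{ut}
On $\ol Q$ we have
\begin{equation}\label{utbounds}
-C\le u_t\le\max\big\{\bar E-f_\ep(m_-),\,C\big\}.
\end{equation}
In particular,
\begin{equation}\label{wP}
w\le C(1+P^q).
\end{equation}
\end{proposition}

\begin{proof}
Since $\cL u_t=0$, the function $u_t=E-w$ attains its maximum and its minimum on $\{0,T\}\times M$. There $E\ge-C$ by \eqref{growth}, and $w\le C$ by the boundary condition and Lemma~\ref{terminal}. This gives the lower bound. Where the density is prescribed we have $E-w\le\bar E-f_\ep(m_-)$. At $t=T$ in case \eqref{bcT} we have $E-w\le C$ by Lemma~\ref{terminal}. This gives the upper bound. Finally, \eqref{wP} follows from $w=E-u_t$ and \eqref{growth}.
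\end{proof}

\section{The global estimate for the density}\label{S5}

\begin{proposition}\label{density}
There is a uniform constant $m_+$ such that $m\le m_+$ on $\ol Q$.
\end{proposition}

\begin{proof}
Fix a smooth nondecreasing function $\varrho\ge1$ on $\R$ with $\varrho(w)=w^\gamma$ for $w\ge2$. Let $G$ satisfy $G'(\ell)=\varrho(f_\ep(e^\ell))$. Then $G'\ge1$ and $G''\ge0$. Consider
\[
Z=G(\ell)+\frac\theta2u^2,
\]
where $\theta\in(0,1)$ will be chosen below. Let $Z$ attain its maximum at $(t_0,x_0)$. Since $G'\ge1$ and $u$ is bounded,
\[
\max_{\ol Q}\ell\le\ell(t_0,x_0)+C .
\]
So it is enough to bound $m(t_0,x_0)$. If $t_0\in\{0,T\}$, this follows from the boundary condition and Lemma~\ref{terminal}.

Suppose that $0<t_0<T$ and that $m(t_0,x_0)$ is large. From now on all quantities are evaluated at $(t_0,x_0)$. Then \eqref{chibounds} holds and $G'=w^\gamma$. By \eqref{wP}, $P$ is large as well. We may therefore use Lemma~\ref{bochner}, and by \eqref{H1}, \eqref{H2} and \eqref{growth},
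\begin{equation}\label{sizes}
w\le CP^q,\qquad L+w\ge cP^q,\qquad cP^q\le|\nabla u|_a^2\le CP^q .
\end{equation}
The condition $\nabla Z=0$ gives
\begin{equation}\label{crit}
\nabla\ell=-\theta u\,w^{-\gamma}\nabla u,\qquad \nabla w=-\theta u\,\chi w^{-\gamma}\nabla u .
\end{equation}
By \eqref{chain}, \eqref{second}, \eqref{B}, \eqref{chibounds}, \eqref{sizes} and \eqref{crit},
\begin{equation}\label{MG}
\begin{aligned}
\cM G(\ell)&\ge w^\gamma\cB-\theta^2u^2w^{-\gamma}\chi_\ell|\nabla u|_a^2\\
&\ge cw^\gamma N^2-CP^{\gamma q+2q-2}-C\theta^2\big(P^{2q}+\chi P^q\big).
\end{aligned}
\end{equation}
By \eqref{chain}, \eqref{first}, \eqref{Mu}, \eqref{sizes} and \eqref{crit},
\begin{equation}\label{Mu2}
\begin{aligned}
\cM\Big(\frac\theta2u^2\Big)&=\theta\big((L+w)^2+\chi|\nabla u|_a^2\big)+\theta u\,\cM u\\
&\ge c\theta\big(P^{2q}+\chi P^q\big)-C\theta^2\chi P^q-C\theta\chi N-CP^{2q-1}.
\end{aligned}
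\end{equation}
The term containing $N$ is absorbed by the first term in \eqref{MG}. Indeed, $\chi w^{-\gamma}\le Cw\le CP^q$ by \eqref{chibounds} and \eqref{sizes}, so
\[
C\theta\chi N\le cw^\gamma N^2+C\theta^2\chi^2w^{-\gamma}\le cw^\gamma N^2+C\theta^2\chi P^q .
\]
Adding \eqref{MG} and \eqref{Mu2} and using $\cM Z\le0$, we obtain
\[
(c\theta-C\theta^2)\big(P^{2q}+\chi P^q\big)\le C\big(P^{\gamma q+2q-2}+P^{2q-1}\big),
\]
with constants independent of $\theta$. Fix $\theta$ so small that $C\theta\le c/2$. Since $\gamma q<2$, it follows that $P\le C$. Then $f(m)\le w\le C$ by \eqref{wP}, and $m\le C$ by \eqref{F1}.
\end{proof}

\section{The gradient estimates}\label{S6}

\begin{theorem}\label{gradient}
We have $|\nabla u|+|u_t|+|w|\le C$ on $\ol Q$.
\end{theorem}

\begin{proof}
By \eqref{growth}, \eqref{utbounds} and $w=E-u_t$, it is enough to bound $\bar E$. We may assume that $\bar E$ is so large that \eqref{utbounds} reads
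\begin{equation}\label{utE}
u_t\le\bar E-f_\ep(m_-).
\end{equation}
Let $K\ge1+\max|u|$ be a uniform constant, and put
\[
z=u+K\Big(\frac{2t}T-1\Big),\qquad Z=E+\frac\theta2z^2 .
\]
Then $|z|\le2K$. Moreover $z\le-1$ at $t=0$, and $z\ge1$ at $t=T$. We require that $\theta\in(0,1)$ satisfy
\[
2\theta K^2\le f(m_-)-f(m_-/2),
\]
and we shall decrease it once more below.

Let $Z$ attain its maximum at $(t_0,x_0)$. At this point $E\ge\bar E-2\theta K^2$, so it suffices to bound $P$ there. By \eqref{utE},
\[
w=E-u_t\ge f_\ep(m_-)-2\theta K^2\ge f_\ep(m_-/2).
\]
Together with Proposition~\ref{density} this gives
\begin{equation}\label{window}
m_-/2\le m(t_0,x_0)\le m_+ .
\end{equation}
Hence $|w|$, $\chi$, $1/\chi$ and $|\chi_\ell|$ are bounded at $(t_0,x_0)$ by uniform constants independent of $\theta$. We may assume that $P$ is large. Then by \eqref{first} and \eqref{growth},
\begin{equation}\label{Xz}
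cP^q\le-Xz=L+w-\frac{2K}T\le CP^q .
\end{equation}

Suppose that $t_0=0$. Then $\nabla Z=0$, so $XZ=Z_t\le0$. On the other hand $\nabla w=\nabla f_\ep(m_0)$ is bounded, and by \eqref{first} and \eqref{Xz},
\[
XZ=-b\cdot\nabla w+\theta z\,Xz\ge-CP^{q-1}+c\theta P^q .
\]
Thus $P\le C/\theta$.

Suppose that $t_0=T$. In case \eqref{bcT} we have $P=|\nabla u_T|\le C$. In case \eqref{bcP} the same calculation gives
\[
0\le XZ\le CP^{q-1}-c\theta P^q,
\]
and again $P\le C/\theta$.

Finally, suppose that $0<t_0<T$. Since $\cM t=0$, we have $\cM z=\cM u$. By \eqref{LM}, Lemma~\ref{bochner}, \eqref{window} and \eqref{Xz},
\[
|\cL z|\le C\big(P^{q/2}|\nabla w|_a+P^qN+P^{2q-1}\big).
\]
From \eqref{chain}, \eqref{second}, \eqref{B} and Young's inequality we now derive
\[
\begin{aligned}
0\ge\cL Z&\ge\chi\cB+|\nabla w|_a^2+\theta(Xz)^2-2K\theta|\cL z|\\
&\ge cN^2+|\nabla w|_a^2+c\theta P^{2q}
-C\theta\big(P^{q/2}|\nabla w|_a+P^qN\big)-CP^{2q-1}\\
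&\ge(c\theta-C\theta^2)P^{2q}-CP^{2q-1}.
\end{aligned}
\]
The constants do not depend on $\theta$. We fix $\theta$ with $C\theta\le c/2$. Then $P\le C$ in all three cases.
\end{proof}

\section{Existence of solutions}\label{S7}

We use the following standard regularity result. Let $\cA(x,\xi)$ be smooth with positive definite Jacobian in $\xi\in\R\times T_x^*M$. Let $u\in C^{2,\alpha}(\ol Q)$ satisfy $\dv_{t,x}\cA(x,u_t,\nabla u)=0$. Assume that on each component of $\partial Q$ either $u$ or the normal component of $\cA$ is a given smooth function. Then $u\in C^\infty(\ol Q)$. Each $C^k$ norm of $u$ is bounded in terms of $|u|_{C^1(\ol Q)}$, the boundary data, and the derivatives and ellipticity of $\cA$ on the corresponding bounded set. The $C^{1,\alpha}$ estimate is in \cite{LU} and \cite[Theorems 1 and 2]{Lie}. The higher estimates follow by differentiating along $M$ and applying Schauder theory.

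\begin{proposition}\label{exist}
Let $H$, $\ep$ and the boundary data be as in Section~\ref{S2}. Then \eqref{mfg} with coupling $f_\ep$ has a solution $(u,m)\in C^\infty(\ol Q)$, $m>0$, satisfying \eqref{bcT} or \eqref{bcP} respectively.
\end{proposition}

\begin{proof}
Let $\mu$ be the mean value of $m_0$. For $0\le s\le1$ consider the data
\[
H^s=(1-s)(1+|p|^2)^{q/2}+sH,\qquad m_i^s=(1-s)\mu+sm_i,\qquad u_T^s=su_T .
\]
They satisfy our hypotheses with constants independent of $s$. For $s=0$ a solution is $m=\mu$, $u=(T-t)(f_\ep(\mu)-1)$. The set of $s$ for which a smooth solution exists is closed, by Proposition~\ref{C0}, Theorem~\ref{gradient} and the regularity result above.

To see that it is open, we apply the implicit function theorem in $C^{2,\alpha}(\ol Q)$. By \eqref{elliptic}, the linearization of $\cQ$ is a symmetric elliptic operator in divergence form without lower order terms. The linearization of $m[u]$ on $\partial Q$ is, up to sign, its conormal derivative. In case \eqref{bcT} the linear problem has a conormal condition at $t=0$ and a Dirichlet condition at $t=T$, so it is uniquely solvable.

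In case \eqref{bcP} we solve instead $\cQ[u]=\lambda$, $\int_Qu=0$, for $u$ and a constant $\lambda$. The linearized conormal problem for the pair $(u,\lambda)$ is uniquely solvable by the Fredholm alternative. Integrating the equation gives $\lambda|Q|=\int_M(m_0^s-m_1^s)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
{\em Step 1. Approximation.} Mollify $H$ in $(x,p)$ in each chart. Patch the results by a partition of unity on $M$, and add $j^{-1}(1+|p|^2)^{q/2}$. This produces smooth Hamiltonians $H^j$ with $H^j_{pp}>0$ which converge to $H$ in $C^1_{\rm loc}$. They satisfy \eqref{H1} and \eqref{H2} with constants independent of $j$. In case \eqref{bcT} they are also bounded in $C^2_{\rm loc}$.

Approximate the boundary data uniformly by smooth ones, keeping the relevant norms bounded and, in case \eqref{bcP}, the two masses equal. Let $\ep_j=0$ if $f(0)=-\infty$, and $\ep_j=1/j$ otherwise. Proposition~\ref{exist} gives solutions $(u^j,m^j)$. Put $w^j=f_{\ep_j}(m^j)$. By Propositions~\ref{C0} and \ref{density} and Theorem~\ref{gradient},
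\begin{equation}\label{uniform}
|u^j|_{C^1(\ol Q)}+m^j+|w^j|\le C .
\end{equation}
Along a subsequence, $u^j\to u$ uniformly and weakly$^*$ in $W^{1,\infty}(Q)$.

{\em Step 2. Passage to the limit.} We use the monotonicity argument of \cite{LL}. Let
\[
B(p',p)=H(x,p')-H(x,p)-H_p(x,p)\cdot(p'-p)\ge0 .
\]
Differentiate $\int_M(u^i-u^j)(m^i-m^j)$ in $t$ and integrate over $(0,T)$. By \eqref{uniform}, the boundary terms and the errors from replacing $H^i,H^j$ by $H$ tend to zero as $i,j\to\infty$. Hence
\begin{equation}\label{mono}
\int_Q(w^i-w^j)(m^i-m^j)+m^iB(\nabla u^j,\nabla u^i)+m^jB(\nabla u^i,\nabla u^j)\to0 .
\end{equation}
Since the densities are bounded above,
\[
(\ep_i\log m^i-\ep_j\log m^j)(m^i-m^j)\ge-C(\ep_i+\ep_j).
\]
So \eqref{mono} also holds with $f(m^i)-f(m^j)$ in place of $w^i-w^j$, and then all three terms are nonnegative.

As $f$ is strictly increasing, $m^j$ is Cauchy in measure. Let $m$ be its limit. As $H$ is strictly convex, $\nabla u^j$ is Cauchy in measure on $\{m>0\}$. After passing to a subsequence, $m^j\to m$ almost everywhere, and $\nabla u^j\to\nabla u$ almost everywhere on $\{m>0\}$. By dominated convergence \eqref{weak} holds, and
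\begin{equation}\label{eqm}
-u_t+H(x,\nabla u)=f(m)\quad\text{a.e. on }\{m>0\}.
\end{equation}
If $f(0)=-\infty$, then $m\ge c$ by \eqref{uniform}. Otherwise $f$ is continuous on $[0,\infty)$, and $w^j\le f(m^j)+C\ep_j$. By the convexity of $H$ we obtain in both cases
\[
-u_t+H(x,\nabla u)\le f(m)\quad\text{a.e. in }Q .
\]

{\em Step 3. Comparison on $\{m>0\}$.} Let $\cS$ be the set of Lipschitz functions satisfying \eqref{sub}. Then $u\in\cS$. We claim that
\begin{equation}\label{claim}
v\le u\quad\text{a.e. on }\{m>0\},\qquad\text{for all }v\in\cS .
\end{equation}
Let $\varphi=(v-u)^+$. By \eqref{sub}, \eqref{eqm} and convexity,
\[
\varphi_t-H_p(x,\nabla u)\cdot\nabla\varphi\ge0\quad\text{a.e. on }\{m>0\}.
\]
The function $t\varphi$ vanishes at $t=0$ and at $t=T$. Using it in \eqref{weak} gives $\int_Qm\varphi\le0$, which proves \eqref{claim}. If $f(0)=-\infty$, then $(u,m)$ is already the required solution.

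{\em Step 4. The region where $m=0$.} Let $f(0)$ be finite. The set $\cS$ is closed under finite maxima. By convexity it is also closed under uniform limits of equi-Lipschitz sequences. It therefore contains the supremum of each of its equi-Lipschitz subfamilies.

Put $\Lambda=\|u_t\|_{L^\infty}$. For $v\in\cS$ and $0\le h\le T$ define
\[
v^h(t,x)=
\begin{cases}
\max\{u(t,x),\,v(t+h,x)-\Lambda h\},& t\le T-h,\\
u(t,x),& t\ge T-h.
\end{cases}
\]
The two definitions agree at $t=T-h$, because $v(T,\cdot)\le u(T,\cdot)$. If $v^h(t,x)>u(t,x)$, then
\[
v(t+h,x)>u(t,x)+\Lambda h\ge u(t+h,x).
\]
By \eqref{claim} we have $m(t+h,x)=0$ at almost every such point, and there
\[
-v^h_t+H(x,\nabla v^h)\le f(0)\le f(m(t,x)).
\]
Thus $v^h\in\cS$, and so $\tilde v=\sup_hv^h$ belongs to $\cS$. Clearly $\tilde v\ge v$ and $\tilde v(T,\cdot)=u(T,\cdot)$. Moreover,
\[
\tilde v(t,x)-\Lambda t=\max\Big\{u(t,x)-\Lambda t,\ \max_{t\le s\le T}\big(v(s,x)-\Lambda s\big)\Big\}
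\]
is nonincreasing in $t$. Consequently,
\[
H(x,\nabla\tilde v)-f(m)\le\tilde v_t\le\Lambda\quad\text{a.e. in }Q .
\]
By \eqref{growth} and the bound on $m$, the functions $\tilde v$ have a uniform Lipschitz constant, independent of $v$. Hence
\[
\hat u=\sup_{v\in\cS}v=\sup_{v\in\cS}\tilde v
\]
belongs to $\cS$ and has a uniformly bounded $W^{1,\infty}$ norm.

By \eqref{claim}, $\hat u=u$ almost everywhere on $\{m>0\}$, and so their first derivatives agree almost everywhere on this set. Thus \eqref{weak} and \eqref{eqm} hold for $\hat u$. It remains to show that
\begin{equation}\label{super}
-\hat u_t+H(x,\nabla\hat u)\ge f(0)\quad\text{a.e. in }Q .
\end{equation}
We argue as in Perron's method \cite{Is}. Suppose that \eqref{super} fails at a point $y_0\in Q$ where $\hat u$ is differentiable. In local coordinates let $l$ be the affine approximation of $\hat u$ at $y_0$, and put
\[
\phi(y)=l(y)+\eta\Big(\frac r2-|y-y_0|\Big).
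\]
Choose first $\eta>0$ and then $r>0$ small. Then $-\phi_t+H(x,\nabla\phi)<f(0)$ almost everywhere in $B_r(y_0)$, and $\phi<\hat u$ on $\partial B_r(y_0)$. Replacing $\hat u$ by $\max\{\hat u,\phi\}$ in this ball gives an element of $\cS$ which exceeds $\hat u$ at $y_0$. This contradiction proves \eqref{super}. Therefore $(\hat u,m)$ is a Lipschitz solution which satisfies \eqref{main} and is maximal in the sense of \eqref{sub}.

{\em Step 5. Uniqueness.} Let $(u,m)$ and $(u',m')$ be Lipschitz solutions. Use $\varphi=u-u'$ in \eqref{weak} for both, and subtract. This gives
\[
\int_Q\big(f(m)-f(m')\big)(m-m')+mB(\nabla u',\nabla u)+m'B(\nabla u,\nabla u')=0 .
\]
Hence $m=m'$, and $\nabla u=\nabla u'$ almost everywhere on $\{m>0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Here $\ep=0$, so Proposition~\ref{exist} gives a smooth solution of \eqref{mfg} with $m>0$. By Step~5, any Lipschitz solution has the same $m$ and $\nabla u$. By the first equation in \eqref{mfg} it also has the same $u_t$. The two value functions therefore differ by a constant, which vanishes in case \eqref{bcT}.
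\end{proof}

\end{document}
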